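\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\de}{\mathrm d}
\newcommand{\e}{\epsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\spr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Dynamic Griffith fracture along curved and free paths]{Dynamic Griffith fracture along curved and free crack paths in planar elasticity and viscoelasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence for planar elastodynamics coupled with Griffith's criterion, for all data of finite energy, along any smooth curved crack path, and with any limiting speed below the Rayleigh speed. No regularity of the tip velocity is assumed, and a Kelvin--Voigt viscosity vanishing near the tip is allowed. The evolutions are stable under variations of the path, which can therefore be left free in a compact class and selected by maximal dissipation. For constant toughness and regular data, the classical energy--dissipation balance holds on an initial time interval, and every supercritical crack moves. The main step is an extension of the Kostrov--Freund formula to curved cracks with Lipschitz motion.
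\end{abstract}

\maketitle

\section{Introduction}

A model of dynamic brittle fracture has two unknowns, the displacement $u$ and the crack $\Gamma_t$. In a planar body $\Omega$ we consider the system
\begin{equation}\label{eq:system}
\ddot u-\dive(\CC Eu+\Psi^2\mathbb BE\dot u)=f\quad\text{in }\Omega\setminus\Gamma_t,
\end{equation}
with traction--free crack faces. Here $Eu$ is the strain, and $\CC$ and $\mathbb B$ are the elasticity and viscosity tensors. The choice $\Psi\equiv0$ gives pure elastodynamics. The crack is $\Gamma_t=\gamma([0,s(t)])$, where the curve $\gamma$ is parametrized by arc--length. According to Griffith~\cite{Grif} and Mott~\cite{Mott}, its growth is governed by the energy release rate $G$ and the toughness $G_c$ through
\begin{equation}\label{eq:griffith}
\dot s\ge0,\qquad G\le G_c,\qquad (G-G_c)\dot s=0.
\end{equation}
If $\mathcal E$ is the sum of the kinetic and elastic energies, this yields the balance
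\begin{equation}\label{eq:mott}
\mathcal E(t)+\int_0^t(\mathbb B\Psi E\dot u,\Psi E\dot u)\,\de\tau+\int_0^tG_c\,\dot s\,\de\tau=\mathcal E(0)+\int_0^t(f,\dot u)\,\de\tau.
\end{equation}

Most of the mathematical literature treats $\Gamma_t$ as a datum, see~\cite{NS,DML,DMLuc,DMT,CLT}. When $\Psi\equiv1$, a growing crack cannot satisfy~\eqref{eq:mott}; this is the viscoelastic paradox. Caponi and Sapio~\cite{CS} proposed to avoid it by letting $\Psi$ vanish near the tip. They solved~\eqref{eq:system} for prescribed cracks and found an explicit antiplane solution satisfying~\eqref{eq:mott}, but they did not address the coupled problem~\eqref{eq:system}--\eqref{eq:griffith}.

The coupled problem is well understood for one--dimensional debonding~\cite{DMLN}. In the plane, the closest results are those of Dal Maso, Larsen, and Toader~\cite{DMLT1,DMLT2}, extended to materials with memory by Cianci~\cite{Cia}. They select an energy--balanced evolution by a maximal dissipation condition, among motions $s$ which obey a speed limit and are piecewise $C^{3,1}$ with bounds fixed in advance. A crack at rest always belongs to this class. For general data it is not shown that the selected evolution satisfies $G\le G_c$, or that it ever moves. In mechanics, \eqref{eq:griffith} is turned into an equation of motion by the formula of Eshelby, Kostrov, and Freund~\cite{Esh,Kos,Fre,Wil}, in which the velocity enters $G$ only through universal factors. That formula rests on the explicit solution for a straight crack in the whole plane; see~\cite{HOV} for a rigorous treatment of the antiplane case.

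Our main result, Theorem~\ref{thm:main}, solves the coupled problem globally in time, along any smooth path and for all data of finite energy. The only constraint on the motion is a limiting speed $\bar c$, which can be any number below the Rayleigh speed $c_R$. If the toughness depends on the velocity and diverges at $\bar c$, then~\eqref{eq:griffith} and~\eqref{eq:mott} hold throughout the evolution. Otherwise the tip may run at speed $\bar c$, and then it dissipates the surplus $G-G_c$. In Theorem~\ref{thm:free} the path is unknown as well, and is selected by a maximal dissipation condition of the type introduced in~\cite{DMLT1,DMLT2}. In Theorem~\ref{thm:const} we show that, for constant toughness and regular data, the speed limit is inactive on an initial time interval, and that the crack starts with positive speed exactly when its static energy release rate exceeds $G_c$. To our knowledge these results are new also for $\Psi\equiv0$.

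The key point is the formula
\begin{equation}\label{eq:freund}
G=\frac{n_0}2\bigl(g_1(\dot s)k_1^2+g_2(\dot s)k_2^2\bigr),
\end{equation}
where $n_0$ is an elastic constant, $g_1,g_2$ are Freund's functions, and $k\in L^2$ depends continuously on $s$ with respect to \emph{uniform} convergence (Theorem~\ref{thm:model}). Thus oscillations of the velocity do not affect $k$, although they radiate waves along the curved crack. To prove this we fix a time $t_0$ and regard $u$ as a solution for the stationary crack $\Gamma_{t_0}$, loaded on the part that was still closed at earlier times. On a straight crack these loads do not contribute to $k(t_0)$, by the Wiener--Hopf argument of~\cite{Kos,Wil}. On a curved crack we use Mourre's method~\cite{Mou,HSS} to show that their singularities have left the tip before $t_0$. The two cases can then be compared on each dyadic scale, with summable errors. Finally, $G$ is computed by Irwin's crack closure integral~\cite{Irw}.

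The material is homogeneous and isotropic, the paths are $C^\infty$, and, as in the papers above, contact between the faces is ignored. We do not prove uniqueness for the coupled problem, nor global existence for constant toughness without a speed limit.

The paper is organized as follows. Section~\ref{s:not} contains the hypotheses and the notion of solution. In Section~\ref{s:ex} we state the existence theorem and introduce a local model. Section~\ref{s:stat} deals with stationary cracks, and Section~\ref{s:mov} with the proof of~\eqref{eq:freund}. The existence theorem is proved in Section~\ref{s:proof}. Free paths and constant toughness are treated in Sections~\ref{s:free} and~\ref{s:const}.

\section{Notation and Preliminary Results}\label{s:not}

We write $(\cdot,\cdot)$ and $\norm\cdot$ for the scalar product and the norm of $L^2$ in the space variables, $B_r$ for the disc of radius $r$ centered at the origin, and $t_\pm:=\max\{\pm t,0\}$. Displacements take values in $\R^2$. For $F\in\R^{2\times2}$ we set $\CC F:=\mu(F+F^T)+\lambda(\operatorname{tr}F)I$, with $\mu>0$ and $\lambda+\mu>0$, and
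\[
c_L:=\sqrt{\lambda+2\mu},\qquad c_S:=\sqrt\mu,\qquad n_0:=\frac{\mu(\lambda+\mu)}{\lambda+2\mu}.
\]
Let $W:=H^1(\R^2\setminus\{x_2=0\})$, let $[\varphi]$ be the upper trace minus the lower trace of $\varphi\in W$, and let $W_l:=\{\varphi\in W:[\varphi]=0\text{ for }x_1>l\}$. At tangential frequency $\xi$, the spectrum of a traction--free half--plane starts at $c_R^2\xi^2$, where $c_R\in(0,c_S)$ is the Rayleigh speed. By this classical fact and Korn's inequality, there is $\alpha_0>0$ such that
\begin{equation}\label{eq:rayleigh}
(\CC\nabla\varphi,\nabla\varphi)\ge\max\{c_R^2\norm{\partial_1\varphi}^2,\ \alpha_0\norm{\nabla\varphi}^2\}\quad\text{for every }\varphi\in W.
\end{equation}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain and let $\partial_D\Omega\subset\partial\Omega$ be a Borel set. We assume the following.
\begin{itemize}
\item[(H1)] The \emph{path} $\gamma\in C^\infty([0,\ell];\overline\Omega)$ is injective, $|\gamma'|=1$, $\gamma(0)\in\partial\Omega$, and $\gamma((0,\ell))\subset\Omega$. It is part of a smooth simple arc which meets $\partial\Omega$ only at its endpoints and divides $\Omega$ into two Lipschitz open sets.
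\item[(H2)] $\mathbb B$ is a bounded, measurable, symmetric, uniformly positive tensor field acting on symmetric matrices. The function $\psi\in C^2(\overline\Omega\times\overline\Omega)$ satisfies $\psi(x,z)=0$ for $|x-z|<r_0$, where $r_0>0$.
\item[(H3)] $0<\bar c<c_R$, and $G_c\colon\Omega\times[0,\bar c]\to(0,+\infty]$ is continuous, nondecreasing in the second variable, and finite on $\Omega\times[0,\bar c)$.
\end{itemize}
Let $V_l$ be the space of functions in $H^1(\Omega\setminus\gamma([0,l]))$ which vanish on $\partial_D\Omega$. The data are
\[
s_0\in(0,\ell),\qquad u^0\in V_{s_0},\qquad u^1\in L^2(\Omega),\qquad f\in L^2_{loc}([0,\infty);L^2(\Omega)).
\]
A \emph{motion} is a Lipschitz function $s\colon[0,T]\to[s_0,\ell)$ with $s(0)=s_0$ and $0\le\dot s\le\bar c$. We set $\Gamma_t:=\gamma([0,s(t)])$, $z(t):=\gamma(s(t))$, and $\Psi(t,x):=\psi(x,z(t))$. As in~\cite{CS}, we define $\Psi E\dot u:=E(\Psi\dot u)-\nabla\Psi\odot\dot u$, where $\odot$ is the symmetrized tensor product.

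\begin{definition}[Weak solution]
Given a motion $s$, a \emph{weak solution} is a function $u$ such that $(u,\dot u)\colon[0,T]\to V_{s(T)}\times L^2(\Omega)$ is weakly continuous and starts from $(u^0,u^1)$, $u(t)\in V_{s(t)}$ for every $t$, $\Psi\dot u\in L^2(0,T;H^1(\Omega\setminus\Gamma_T))$, and
\[
\int_0^T\bigl[-(\dot u,\dot\varphi)+(\CC Eu,E\varphi)+(\mathbb B\Psi E\dot u,\Psi E\varphi)-(f,\varphi)\bigr]\de t=0
\]
for every $\varphi\in L^2(0,T;V_{s(T)})\cap H^1_0(0,T;L^2(\Omega))$ with $\varphi(t)\in V_{s(t)}$ for a.e.\ $t$.
\end{definition}

By~\cite[Theorem 3.1]{CS}, for every motion there is a weak solution such that $(u,\dot u)$ is strongly continuous at $t=0$. Weak solutions on adjacent time intervals can be glued if their Cauchy data match: one cuts off the test function near the junction and uses the weak continuity of $\dot u$. We set $\mathcal E(t):=\frac12\norm{\dot u(t)}^2+\frac12(\CC Eu(t),Eu(t))$.

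We define the energy release rate by the usual domain integral. Let $\A(x)$ be a smooth symmetric tensor field, equal to $\CC$ when we work in $\Omega$. For a vector field $X=(X_0,X')$ in the variables $(t,x)$ we write $Xu:=X_0\dot u+\nabla u\,X'$. With $\mathcal L:=\frac12|\dot u|^2-\frac12\A\nabla u\cdot\nabla u$, we set
\begin{align*}
\mathcal R(u;\varphi)&:=\iint\bigl[\dot u\cdot\dot\varphi-\A\nabla u\cdot\nabla\varphi+f\cdot\varphi\bigr]\de x\,\de t,\\
\mathcal N(u;X)&:=\iint\Bigl[\dot u\cdot(\partial_tX)u-\sum_{i=1}^2(\A\nabla u)e_i\cdot(\partial_iX)u-\mathcal L\dive_{t,x}X+\tfrac12(X\A)\nabla u\cdot\nabla u+f\cdot Xu\Bigr]\de x\,\de t.
\end{align*}

\begin{definition}[Energy release rate]\label{def:G}
A function $G\in L^1(0,T)$ is the \emph{energy release rate} of $u$ if
\[
\mathcal N(u;(0,X'))=-\int_0^TG(t)\,X'(t,z(t))\cdot\gamma'(s(t))\,\de t
\]
for every $X'\in C_c^\infty((0,T)\times\Omega;\R^2)$ tangent to $\gamma$ and supported in $\{|x-z(t)|<r_0\}$.
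\end{definition}

\begin{definition}[Griffith evolution]
A triple $(\gamma,s,u)$, formed by a path, a motion, and a weak solution, is a \emph{Griffith evolution} on $[0,T]$ if $u$ has an energy release rate $G$, for every $t\in[0,T]$
\begin{equation}\label{eq:balance}
\mathcal E(t)+\int_0^t(\mathbb B\Psi E\dot u,\Psi E\dot u)\,\de\tau+\int_0^tG\dot s\,\de\tau=\mathcal E(0)+\int_0^t(f,\dot u)\,\de\tau,
\end{equation}
and a.e.\ in $(0,T)$
\begin{equation}\label{eq:law}
G\le G_c(z,\dot s)\ \text{ if }\dot s<\bar c,\qquad G\ge G_c(z,\dot s)\ \text{ if }\dot s>0.
\end{equation}
\end{definition}

\begin{remark}
If $\dot s<\bar c$ a.e., then~\eqref{eq:law} and~\eqref{eq:balance} are exactly~\eqref{eq:griffith} and~\eqref{eq:mott}. This is automatic when $G_c(\cdot,\bar c)=+\infty$, since $G$ is finite a.e.
\end{remark}

\begin{lemma}\label{lem:inner}
Let $u$ be of class $H^1$ in $(t,x)$ outside $\R\times\Gamma$, where $\Gamma$ is a smooth curve. Let $X$ be smooth and compactly supported, with $X'$ tangent to $\Gamma$, and let $e^{hX}$ be its flow. Then
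\begin{equation}\label{eq:inner1}
\mathcal N(u;X)=\lim_{h\to0}\frac1{2h}\mathcal R\bigl(u;u\circ e^{hX}-u\circ e^{-hX}\bigr).
\end{equation}
If $\chi$ is a smooth cut--off function and $b\in\R^3$ is a constant vector tangent to $\R\times\Gamma$, then, locally uniformly in $b$,
\begin{equation}\label{eq:inner2}
\mathcal N(u;\chi b)=\lim_{h\to0}\frac1{2h}\mathcal R\bigl(u;\chi\,(u(\cdot+hb)-u(\cdot-hb))\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $D$ be the gradient in $(t,x)$. In the quadratic term containing $u\circ e^{-hX}$ we change variables by $e^{hX}$. Since $\A$ is symmetric, the quadratic part of~\eqref{eq:inner1} becomes a single bilinear form in $Du$ and $(Du)\circ e^{hX}$. Its coefficients are difference quotients of smooth functions and converge uniformly, while $(Du)\circ e^{hX}\to Du$ in $L^2$. Computing the limit of the coefficients gives the quadratic part of $\mathcal N$. The term with $f$ converges because the difference quotient of $u$ tends to $Xu$ in $L^2$. The proof of~\eqref{eq:inner2} is the same.
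\end{proof}

In particular $\mathcal N$, like $\mathcal R$, is invariant under area--preserving changes of the space variables.

\section{Existence}\label{s:ex}

The following theorem is our main result. It is proved in Section~\ref{s:proof}.

\begin{theorem}\label{thm:main}
Assume {\rm(H1)--(H3)}. For all data $s_0,u^0,u^1,f$ there exist $T_*\in(0,+\infty]$ and a pair $(s,u)$ such that $(\gamma,s,u)$ is a Griffith evolution on $[0,T]$ for every $T<T_*$. Moreover, $u\in C^0([0,T];V_{s(T)})\cap C^1([0,T];L^2(\Omega))$. Either $T_*=+\infty$, or the tip reaches the end of the path, that is, $s(t)\to\ell$ as $t\to T_*$.
\end{theorem}

The analysis near the tip is carried out in a local model, in which the crack is straightened and its curvature is carried by the coefficients. Let $L:=10(1+c_L)$. Let $\varepsilon_0>0$ be a small number, depending only on $\CC$ and $\bar c$, which is fixed in the proof of Lemma~\ref{lem:key}. We consider pairs $(\A,O)$ with the following properties:
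\begin{itemize}
\item[(A1)] $\A$ is a smooth field of symmetric nonnegative tensors on $\R^2$, $\A=\CC$ outside $B_{2L}$, and $\norm{\A-\CC}_{C^1}\le\varepsilon_0$;
\item[(A2)] $O\colon\R\to SO(2)$ is smooth, $O=I$ outside $(-2L,2L)$, and $|O-I|\le\varepsilon_0$;
\item[(A3)] $\A(x_1,0)(O(x_1)F)\cdot(O(x_1)F)=\CC F\cdot F$ for $|x_1|\le L$ and $F\in\R^{2\times2}$.
\end{itemize}
Let $\mathfrak A$ be a set of such pairs which is compact in $C^\infty$. Let $\mathcal S$ be the set of Lipschitz functions $s\colon\R\to\R$ with $0\le\dot s\le\bar c$ which vanish for $t\le0$ and are constant for $t\ge1$. It is convex, and compact for the uniform convergence. Let $\mathcal F:=\{f\in L^2(\R^3;\R^2):f=0\text{ for }t<-1\}$.

A \emph{model solution} is a function $u\in L^\infty_{loc}(\R;W)$, with $\dot u\in L^\infty_{loc}(\R;L^2)$, $u(t)\in W_{s(t)}$, and $u=0$ for $t<-1$, such that $\mathcal R(u;\varphi)=0$ for every $\varphi\in L^2(\R;W)\cap H^1(\R;L^2)$ with compact support in time and $\varphi(t)\in W_{s(t)}$. It exists by the existence theorem of~\cite{DMT} for wave equations on an increasing family of Hilbert spaces. The functions $g_1,g_2$ below are defined in~\eqref{eq:M}. They are continuous and decrease strictly from $1$ to $0$ on $[0,c_R)$.

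\begin{theorem}\label{thm:model}
For every $(\A,O)\in\mathfrak A$, $s\in\mathcal S$, and $f\in\mathcal F$ the model solution $u$ is unique, and there is $k\in L^2_{loc}(\R;\R^2)$ with the following properties.
\begin{itemize}
\item[$(i)$] If $G$ is given by~\eqref{eq:freund}, then for every $X\in C_c^\infty(\R^3;\R^3)$ with $X_2=0$ on $\{x_2=0\}$
\begin{equation}\label{eq:flux}
\mathcal N(u;X)=\int_\R G(t)\bigl(\dot s(t)X_0-X_1\bigr)(t,s(t),0)\,\de t.
\end{equation}
\item[$(ii)$] The map $(\A,O,s,f)\mapsto k$ is linear in $f$ and continuous from $\mathfrak A\times\mathcal S\times\mathcal F$ to $L^2_{loc}$.
\item[$(iii)$] If $f\in H^1(\R;L^2)$, then $k$ is continuous and $k(0)=\frac{\sqrt\pi}2\beta$, where $\beta$ is the opening coefficient of $O(0)^Tu(0)$ defined in Lemma~\ref{lem:tip}.
\end{itemize}
\end{theorem}

\section{Stationary Cracks}\label{s:stat}

If $\mathcal R(u;\varphi)=0$ whenever $[\varphi]=0$, the \emph{traction} of $u$ is the distribution $\sigma$ in the variables $(t,x_1)$ defined by
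\begin{equation}\label{eq:traction}
\mathcal R(u;\varphi)=\spr\sigma{[\varphi]}.
\end{equation}
This also makes sense when $u$ is a distribution in time with values in $W$. For a family of distributions, we write $e=O(\omega)$ in $\mathcal D'$ if there is an integer $n$ such that $|\spr e\eta|\le C_K\,\omega\norm\eta_{C^n}$ for every compact set $K$ and every $\eta$ supported in $K$.

We first recall the Wiener--Hopf factorization. Let $\A=\CC$ and $f=0$, and let $u$ be tempered and vanish for large negative times. Apply the transform with kernel $e^{-pt-i\xi x_1}$, $\operatorname{Re}p>0$. Solving the Lam\'e system in the two half--planes gives, for $\phi:=[u]$, the classical relations (see~\cite{Fre})
\begin{equation}\label{eq:DtN}
\hat\sigma_j=-N_j\hat\phi_j,\qquad N_1=\frac{\mu^2D}{2p^2\alpha_S},\qquad N_2=\frac{\mu^2D}{2p^2\alpha_L},
\end{equation}
where $\alpha_{L,S}:=(\xi^2+p^2/c_{L,S}^2)^{1/2}$ and $D:=(\xi^2+\alpha_S^2)^2-4\xi^2\alpha_L\alpha_S$.

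\begin{lemma}\label{lem:WH}
There are functions $\theta_j\colon(0,1/c_R)\to[0,1]$, equal to $\frac12$ on $(0,1/c_L)$ and to $1$ on $(1/c_S,1/c_R)$, such that $N_j=n_0N_j^+N_j^-$, where
\[
N_j^\pm(p,\xi):=\Bigl(\frac p{c_L}\pm i\xi\Bigr)^{1/2}\exp\int_{1/c_L}^{1/c_R}\frac{p\,\theta_j(m)}{mp\pm i\xi}\,\de m.
\]
Both $N_j^\pm$ and $(N_j^\pm)^{-1}$ are transforms of tempered distributions supported in $\Sigma_\pm:=\{c_Rt\le\pm x_1\le c_Lt\}$.
\end{lemma}

\begin{proof}
The function $F(w):=N_j(\sqrt w,1)$ is holomorphic outside $(-\infty,-c_S^2]$, with $F(0)=n_0$ and $F(-c_R^2)=0$. If $U$ is the transformed solution with jump $e_j$, then $F(w)=w\norm U^2+(\CC\nabla U,\nabla U)$. Hence $F$ maps the upper half--plane into itself. In particular it is increasing on $(-c_S^2,\infty)$. The Nevanlinna representation of $\log F$, whose imaginary part is bounded, reads
\[
F(w)=n_0\exp\int_0^{1/c_R}\frac{2mw}{1+m^2w}\,\theta_j(m)\,\de m,\qquad\theta_j(m):=\frac1\pi\arg F(-m^{-2}+i0).
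\]
The stated values of $\theta_j$ follow because $F$ is negative on $(-c_S^2,-c_R^2)$ and has purely imaginary boundary values on $(-\infty,-c_L^2)$. Since $N_j=|\xi|F(p^2/\xi^2)$, partial fractions give the factorization.

The factor $N_j^\pm$ is holomorphic in the tube of complex $(p,\xi)$ where $\delta:=\min_m\operatorname{Re}(mp\pm i\xi)>0$, the minimum being over $[1/c_L,1/c_R]$. There $|mp\pm i\xi|\ge\max\{\delta,|p||m-m_0|\}$ for some real $m_0$, so the modulus of the exponent is at most $C+2\log(1+|p|/\delta)$. Thus $N_j^\pm$ and its inverse grow polynomially in $|p|$, $|\xi|$, and $1/\delta$. The Paley--Wiener theorem for cones~\cite{Vla} gives the last assertion.
\end{proof}

We denote these distributions by the same symbols, and for $|v|<c_R$ we set
\begin{equation}\label{eq:M}
M_j(v):=\exp\int_0^{1/c_R}\frac{v\,\theta_j(m)}{1+mv}\,\de m,\qquad g_j(v):=\frac{M_j(-v)}{M_j(v)}=\exp\Bigl(-\int_0^{1/c_R}\frac{2v\,\theta_j(m)}{1-m^2v^2}\,\de m\Bigr).
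\end{equation}
Let $\mathcal D'_-$ and $\mathcal D'_+$ be the spaces of distributions supported in $\{x_1\le\bar c\,t_+\}$ and in $\{x_1\ge-\bar c\,t_-\}$, respectively. If $K$ is compact, then $K-\Sigma_-$ meets the first set in a compact set. Since $\bar c<c_R$, the same holds for $K-\Sigma_+$ and the second set. Therefore the convolutions with $N_j^\pm$ and $(N_j^\pm)^{-1}$ are causal, continuous, mutually inverse operators on $\mathcal D'_\pm$, and they preserve bounds $O(\omega)$ in $\mathcal D'$. For $\phi\in\mathcal D'_-$ and $\sigma\in\mathcal D'_+$ we define
\begin{equation}\label{eq:q}
q_j^-:=N_j^-*\phi_j,\qquad q_j^+:=n_0^{-1}(N_j^+)^{-1}*\sigma_j,\qquad q:=q^-+q^+.
\end{equation}
Notice that \emph{$q=0$ whenever~\eqref{eq:DtN} holds}. The scaling $u^r:=r^{-1/2}u(r\,\cdot)$ in space and time corresponds to $\phi^r:=r^{-1/2}\phi(r\,\cdot)$, $\sigma^r:=r^{1/2}\sigma(r\,\cdot)$, and $q^r:=q(r\,\cdot)$. For $0\le v\le\bar c$, the operator $N_j^\pm$ acts on functions of $\pm(x_1-vt)$ as $M_j(\mp v)$ times the Riemann--Liouville derivative of order $\frac12$. This is seen by taking $p=\mp v\zeta$ and $i\xi=\pm\zeta$, with $\zeta>0$, in its symbol. Hence
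\begin{equation}\label{eq:steady}
N_j^-*(vt-x_1)_+^{1/2}=\frac{\sqrt\pi}2M_j(v)\,1_{\{x_1<vt\}},\qquad(N_j^+)^{-1}*(x_1-vt)_+^{-1/2}=\frac{\sqrt\pi}{M_j(-v)}\,1_{\{x_1>vt\}}.
\end{equation}

Next we recall the expansion at a stationary tip. Let $B_r^*$ be the disc $B_r$ slit along the negative $x_1$--axis. Let $S_1,S_2$ be the static singular solutions of the Lam\'e system. They are homogeneous of degree $\frac12$, and $S_j$ has jump $(-x_1)_+^{1/2}e_j$ and traction $\frac{n_0}2(x_1)_+^{-1/2}e_j$. We write $\beta S:=\beta_1S_1+\beta_2S_2$.

\begin{lemma}\label{lem:tip}
Let $Y\in H^1(B_d^*)$ satisfy $(\CC\nabla Y,\nabla\varphi)=(F_0,\varphi)+(F_1,\nabla\varphi)$ for every $\varphi\in W_0$ supported in $B_d$. Assume that $(\nabla Y,F_0,|x|^{-1}F_1)$ has norm at most $\mathcal M$ in $L^2(B_d)$. Then there is a unique $\beta\in\R^2$, called the \emph{opening coefficient}, such that
\begin{equation}\label{eq:tip}
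|\beta|\le C\mathcal M,\qquad\norm{\nabla(Y-\beta S)}_{L^2(B_r)}\le C\mathcal Mr^{3/4}\quad\text{for }r\le d.
\end{equation}
Assume moreover that this triple depends on $t\in[-d,d]$, with Lipschitz norm at most $\mathcal M$. Let $\phi:=[Y]$ and $\spr{\sigma(t)}{[\varphi]}:=(F_0,\varphi)+(F_1-\CC\nabla Y,\nabla\varphi)$. Then, as $r\to0$,
\begin{equation}\label{eq:tipq}
q^r=\tfrac{\sqrt\pi}2\beta(0)+O(\mathcal Mr^{1/4})\quad\text{in }\mathcal D'.
\end{equation}
\end{lemma}

\begin{proof}
If $F_0=F_1=0$, then $Y-\beta S$ is of class $H^2$ on each side of the axis near the origin, for a suitable $\beta$, see~\cite{Gri}. This gives~\eqref{eq:tip} with exponent $\frac78$. In general, let $\mathsf e(r):=\min_\beta\norm{\nabla(Y-\beta S)}_{L^2(B_r)}$. By the Korn and Poincar\'e inequalities, the solution in $B_r^*$ with right--hand side $(F_0,F_1)$ which vanishes on $\partial B_r$ has gradient of norm at most $C\mathcal Mr$. Subtracting it from $Y$ we obtain $\mathsf e(\tau r)\le C\tau^{7/8}\mathsf e(r)+C\mathcal Mr$ for $\tau\in(0,1)$. Iterating with $\tau$ small gives $\mathsf e(r)\le C\mathcal Mr^{3/4}$. Since $\norm{\nabla(\beta S)}_{L^2(B_r)}$ is comparable to $|\beta|r^{1/2}$, the minimizers converge at rate $r^{1/4}$, and~\eqref{eq:tip} follows.

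In the time--dependent case $\beta$ is Lipschitz, by linearity. By~\eqref{eq:tip} and the Poincar\'e and trace inequalities on slit discs, $\phi^r$ and $\sigma^r$ differ from the jump and the traction of $\beta(0)S$ by $O(\mathcal Mr^{1/4})$ in $\mathcal D'$. Then~\eqref{eq:tipq} follows from~\eqref{eq:steady} with $v=0$.
\end{proof}

The last lemma of this section says that singularities leave the tip of a slightly curved crack almost at the Rayleigh speed, or faster. Let $\A$ be smooth, symmetric, and nonnegative, with
\begin{equation}\label{eq:class}
|\A-\CC|+|x\cdot\nabla\A|\le\varepsilon_1,\qquad|(x\cdot\nabla)^n\A|\le C_n\quad\text{for every }n.
\end{equation}
These conditions are invariant under dilations. Let $H$ be the self--adjoint operator associated with the form $a(\varphi,\varphi):=(\A\nabla\varphi,\nabla\varphi)$ on $W_0$, and let $\mathcal U(t):=H^{-1/2}\sin(t_+\sqrt H)$.

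\begin{lemma}\label{lem:escape}
For every $c\in(0,c_R)$ there is $\varepsilon_1>0$ with the following property. Let $\chi_i\in C_c^\infty(B_{d_i})$, $i=0,1$, and let $I$ be a compact interval contained in $((d_0+d_1)/c,\infty)$. Then $t\mapsto\chi_0\,\mathcal U(t)\chi_1$ is bounded in $C^n(I;\mathscr L(W_0';W_0))$ for every $n$, uniformly with respect to $\A$ satisfying~\eqref{eq:class}.
\end{lemma}

\begin{proof}
Fix $c_1\in(c,c_R)$ and $\e\in(0,\frac1{10})$ such that $(1+4\e)c\le(1-4\e)c_1$. We use complex--valued functions and a small parameter $h>0$. We denote by $O(h^\infty)$ a quantity which is $O(h^n)$ for every $n$, and by $\Pi$ the spectral projection of $h\sqrt H$ on $[1-2\e,1+2\e]$.

\emph{Step 1: commutators.} Let $Z(x)$ be either $x$, or $x$ times a smooth radial function with compact support. Let $A_Z:=-i(Z\cdot\nabla+\frac12\dive Z)$, and write $A$ for $A_Z$ when $Z(x)=x$. The unitary group $e^{i\theta A_Z}$ is induced by the flow of $Z$, which preserves the slit. By~\eqref{eq:class}, the form of $H_\theta:=e^{-i\theta A_Z}He^{i\theta A_Z}$ depends smoothly on $\theta$ near $0$, with all derivatives bounded on $W_0$. Hence $R_\theta:=(1+h^2H_\theta)^{-1}$ is smooth in $\theta$, uniformly in $h$, as an operator from $L^2$ to $W_0$ with the norm $\norm\varphi+h\norm{\nabla\varphi}$. The same holds for $\rho(h\sqrt{H_\theta})$ with $\rho\in C_c^\infty(0,\infty)$: write it as $R_\theta\tilde\rho(R_\theta)$, and use the Fourier representation of $\tilde\rho$ and Duhamel's formula.

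It follows that $Q=\rho(h\sqrt H)$ has uniformly bounded iterated commutators $Q_n:=[Q_{n-1},A_Z]$, $Q_0:=Q$. So does $Q=hA_Z\rho(h\sqrt H)$ if $Z$ has compact support. For such operators, and for real $b$ with $b'\in C_c^\infty(\R)$, we have the expansion \cite[Section 3]{HSS}
\begin{equation}\label{eq:exp}
[Q,b(hA_Z)]=\sum_{n=1}^{N-1}\frac{h^n}{n!}b^{(n)}(hA_Z)\,Q_n+O(h^N).
\end{equation}
Let $\tilde b$ be a function of the same type which equals $1$ on $\supp b'$. By~\eqref{eq:exp} and its adjoint,
\begin{equation}\label{eq:loc}
[Q,b(hA_Z)]=\tilde b(hA_Z)\,O(h)\,\tilde b(hA_Z)+O(h^\infty).
\end{equation}

\emph{Step 2: localization of $hA$.} Let $m_i:=(1+4\e)d_i/c_1$. We claim that
\begin{equation}\label{eq:ell}
\chi_i\,b(hA)\,\Pi=O(h^\infty)\quad\text{if $1-b\in C_c^\infty(\R)$ and $b=0$ near $[-m_i,m_i]$.}
\end{equation}
Choose $Z$ with compact support, $|Z|\le d_i$, and $Z(x)=x$ on a disc containing $\supp\chi_i$. If $\varepsilon_1$ is small, depending on $c_1$, then
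\begin{equation}\label{eq:garding}
\norm{A_Z\varphi}\le\frac{d_i}{c_1}\norm{\sqrt H\varphi}+C\norm\varphi\quad\text{for every }\varphi\in W_0.
\end{equation}
Indeed, a quadratic partition of unity changes $\norm{Z\cdot\nabla\varphi}^2$ and $a(\varphi,\varphi)$ by $O(\norm\varphi^2)$, so we may assume that $\varphi$ has small support. If the support avoids the axis, we use $(\CC\nabla\varphi,\nabla\varphi)\ge c_S^2\norm{\nabla\varphi}^2$. Otherwise $Z_2$ is as small as we wish on the support, and we use~\eqref{eq:rayleigh}.

Let $Q:=hA_Z\rho(h\sqrt H)$, where $0\le\rho\le1$, $\supp\rho\subset(0,1+3\e)$, and $\rho=1$ on $[1-2\e,1+2\e]$. By~\eqref{eq:garding} we have $\norm Q\le(1+3\e)d_i/c_1+Ch$. Writing $b$ for $b(hA_Z)$, we obtain from~\eqref{eq:loc}
\[
m_i\norm{b\,\Pi}\le\norm{b\,hA_Z\Pi}=\norm{b\,Q\Pi}\le\norm Q\,\norm{b\,\Pi}+Ch\norm{\tilde b\,\Pi}+O(h^\infty),
\]
where $\tilde b$ is again as in~\eqref{eq:ell}. We absorb the first term on the right and iterate, and we get $b(hA_Z)\Pi=O(h^\infty)$. Finally, $\chi_ie^{i\theta A}=\chi_ie^{i\theta A_Z}$ for small $|\theta|$. The Fourier representation of $1-b$ then gives $\chi_ib(hA)=\chi_ib(hA_Z)+O(h^\infty)$, and~\eqref{eq:ell} follows.

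\emph{Step 3: Mourre's inequality.} Let $P:=\rho(h\sqrt H)$, where now $\rho\in C_c^\infty(0,\infty)$ is real and $\rho(y)=y$ on $[\frac12,2]$. The form of $i[H,A]$ is $2a(\varphi,\varphi)-((x\cdot\nabla\A)\nabla\varphi,\nabla\varphi)$, so $i[H,A]\ge2(1-\e)H$ for small $\varepsilon_1$. Since $\rho(y)^2=y^2$ near $[1-2\e,1+2\e]$, the operator $K:=\Pi\,i[P,A]\,\Pi$ satisfies
\[
PK+KP=\Pi\,i[h^2H,A]\,\Pi\ge2(1-\e)P^2\Pi.
\]
Therefore
\begin{equation}\label{eq:mourre}
K=\int_0^\infty e^{-\tau P}(PK+KP)e^{-\tau P}\,\de\tau\ge(1-\e)P\Pi\ge(1-3\e)\Pi.
\end{equation}

\emph{Step 4: propagation.} We adapt the minimal velocity argument of~\cite{HSS}. Let $\rho_0\in C_c^\infty(1-\e,1+\e)$, let $\norm{w_0}\le1$, and let $w(t):=e^{-it\sqrt H}\rho_0(h\sqrt H)\chi_1w_0$, so that $ih\dot w=Pw$. For real $b\in C_c^\infty(m_1,\infty)$ set $\Theta(y):=\int_{-\infty}^yb^2$, and choose $\tilde b\in C_c^\infty(m_1,\infty)$ equal to $1$ on $\supp b$. We evaluate these functions at the operator $(1-4\e)t-hA$. By~\eqref{eq:exp} and~\eqref{eq:loc},
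\[
\frac{\de}{\de t}(\Theta w,w)\le(1-4\e)\norm{bw}^2-(i[P,A]bw,bw)+Ch\norm{\tilde bw}^2+O(h^\infty).
\]
Commuting $b$ with a smooth function of $h\sqrt H$ which equals $1$ on $\supp\rho_0$ and is supported in $(1-2\e,1+2\e)$, we find $\norm{(1-\Pi)bw}\le Ch\norm{\tilde bw}+O(h^\infty)$. Moreover, $\Theta w=O(h^\infty)$ at $t=0$, by the adjoint of~\eqref{eq:ell} and by~\eqref{eq:loc}. Hence~\eqref{eq:mourre} gives, for bounded $t\ge0$,
\[
(\Theta w,w)(t)+\e\int_0^t\norm{bw}^2\,\de\tau\le Ch\int_0^t\norm{\tilde bw}^2\,\de\tau+O(h^\infty).
\]
By iteration, the left--hand side is $O(h^\infty)$. Thus, for every $m>m_1$, the spectral projection of $w(t)$ on $\{hA\le(1-4\e)t-m\}$ is $O(h^\infty)$. On $I$ we have $(1-4\e)t>m_0+m_1$, so~\eqref{eq:ell} with $i=0$ yields
\begin{equation}\label{eq:decay}
\chi_0\,e^{\pm it\sqrt H}\rho_0(h\sqrt H)\,\chi_1=O(h^\infty)\quad\text{in }\mathscr L(L^2;L^2),\text{ for }t\in I.
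\end{equation}
The sign $+$ is obtained by complex conjugation.

Caccioppoli's inequality reads $\norm{\chi_i\varphi}_{W_0}\le C(\norm{\tilde\chi_i\varphi}+\norm{\tilde\chi_iH\varphi})$, where $\tilde\chi_i=1$ on $\supp\chi_i$. By this inequality and duality, \eqref{eq:decay} holds in $\mathscr L(W_0';W_0)$. Each time derivative costs a factor $h^{-1}$. We conclude by summing over a partition of unity in frequency, with $h=(1+\e)^{-n}$. The part with bounded frequencies is obviously smooth in $t$.
\end{proof}

\section{The Energy Release Rate of a Moving Crack}\label{s:mov}

In this section we prove Theorem~\ref{thm:model}. We first take $f\in C_c^\infty((-1,\infty);L^2)$ and any model solution $u$. We fix $T_0>0$ and a bound $\mathcal M$ for $\norm f_{L^2(\R^3)}$ and for $\norm{\dot u(t)}+\norm{\nabla u(t)}$, $t\le T_0+1$.

Let $\phi$ and $\sigma$ be the jump and the traction of $u$, both multiplied by $O(x_1)^T$, and let $q^\pm$ and $q$ be given by~\eqref{eq:q}. Then $\phi$ and $q^-$ are supported in $\{x_1\le s(t)\}$, while $\sigma$ and $q^+$ are supported in $\{x_1\ge s(t)\}$. The superscript $t_0,r$ denotes the scaling of Section~\ref{s:stat} centered at the tip $(t_0,s(t_0))$. On bounded time intervals the first derivatives of $u^{t_0,r}$ are $O(\mathcal Mr^{-1/2})$ in $L^2$, and the $L^2$ norm of the force is invariant under the scaling. Hence, for $t_0\le T_0$ and small $r$,
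\begin{equation}\label{eq:crude}
\phi^{t_0,r},\ \sigma^{t_0,r},\ (q^\pm)^{t_0,r}=O(\mathcal Mr^{-1/2})\quad\text{in }\mathcal D'.
\end{equation}
The sum $q$ behaves much better.

\begin{lemma}\label{lem:key}
There is a continuous function $k$ such that, for $t_0\le T_0$ and $r\le1$,
\begin{equation}\label{eq:key}
q^{t_0,r}=k(t_0)+O(r^{1/5})\quad\text{in }\mathcal D'(\{t<0\}),
\end{equation}
with constants depending on $\mathfrak A$, $T_0$, $\mathcal M$, and $f$, but not on $s$. Moreover,
\begin{equation}\label{eq:sup}
|k(t_0)|\le C\bigl(\mathcal M+\norm f_{H^1(\R;L^2)}\bigr),
\end{equation}
with $C$ depending only on $\mathfrak A$ and $T_0$, and $k(0)$ is as in Theorem~\ref{thm:model}$(iii)$.
\end{lemma}

\begin{proof}
We move $(t_0,s(t_0),0)$ to the origin and replace $u$ by $O(s(t_0))^Tu$. By (A1)--(A3), the new tensor satisfies $|\A(x)-\CC|\le C|x|$. We fix $c\in(\bar c,c_R)$, and we choose $\varepsilon_0$ so small that the new tensor satisfies~\eqref{eq:class} with the number $\varepsilon_1$ of Lemma~\ref{lem:escape}. By~\eqref{eq:crude}, freezing the rotation changes $q^r$ by $O(\mathcal Mr^{1/2})$. We may therefore compute $q$ from the jump and the traction of the new $u$. We fix a test function $\eta$ supported in a compact set $K\subset\{t<0\}$, with $\norm\eta_{C^n}\le1$ for a large $n$.

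\emph{Step 1: decomposition.} For $t<0$ we have $u(t)\in W_0$. Let $F:=\ddot u+Hu-f$, which is a distribution on $(-\infty,0)$ with values in $W_0'$. It acts by $\varphi\mapsto-\mathcal R(u;\varphi)$, so it only depends on $[\varphi]$ and is supported in $\{\bar c\,t\le x_1\le0,\ x_2=0\}$. Choose $\zeta\in C_c^\infty(-2,-\frac12)$ such that $\sum_R\zeta(t/R)=1$ for $t<0$, where $R$ runs over the powers of $2$. By uniqueness for the stationary crack,
\[
u=\mathcal U*f+\sum_{R\le R_0}u_R\quad\text{for }t<0,\qquad u_R:=\mathcal U*(\zeta(\cdot/R)F).
\]
The convolutions are in time, $R_0$ depends on $T_0$, and the sum is locally finite. Each term has jump in $\mathcal D'_-$ and traction in $\mathcal D'_+$, and $q$ splits accordingly as $q_f+\sum_Rq_R$.

The function $Y=\mathcal U*f$ is smooth in time with values in $W_0$. Lemma~\ref{lem:tip}, with $F_0=f-\ddot Y$ and $F_1=(\CC-\A)\nabla Y$, gives
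\begin{equation}\label{eq:qf}
q_f^r=k_f+O(r^{1/4}),\qquad|k_f|\le C\norm f_{H^1(\R;L^2)},
\end{equation}
where $2k_f/\sqrt\pi$ is the opening coefficient of $Y(0)$. We shall find vectors $k_R$, independent of $\eta$, such that
\begin{equation}\label{eq:qR}
|k_R|\le C\mathcal MR^{1/4},\qquad|\spr{q_R^r-k_R}\eta|\le C\mathcal M\min\{R,r\}^{1/4}.
\end{equation}

\emph{Step 2: comparison with the straight crack.} We rescale $u_R$ by $R$ and divide it by $\mathcal MR^{-1/2}$. The resulting $U$ solves the problem for the stationary crack with tensor $\A_R(x):=\A(Rx)$. Its load is bounded in $H^{-1}(\R;W_0')$ and supported in
\[
\{-2\le t\le-\tfrac12,\ \bar c\,t\le x_1\le0,\ x_2=0\}.
\]
Let $U^0$ be the solution with the same load and with tensor $\CC$, and let $Y:=U-U^0$. The jump and the traction of $U^0$ satisfy~\eqref{eq:DtN}, so its $q$ vanishes. Hence the distribution $q_U$ associated with $U$ can be computed from $[Y]$ and from the difference of the two tractions, which is
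\begin{equation}\label{eq:diff}
[\varphi]\mapsto\int\bigl[(F_0,\varphi)+(F_1-\CC\nabla Y,\nabla\varphi)\bigr]\de t,\qquad F_0:=-\ddot Y,\quad F_1:=(\CC-\A_R)\nabla U.
\end{equation}

On bounded time intervals, $\mathcal U*$ maps loads in $H^m(W_0')$ which vanish for $t<-2$ to $H^m(L^2)$. By the equation, it maps them to $H^{m-2}(W_0)$. Thus $U$ is bounded in $H^{-3}(-3,1;W_0)$, and by finite speed of propagation it is supported in a fixed disc for $t<1$. The function $Y$ solves the problem with tensor $\CC$ and load $\varphi\mapsto(F_1,\nabla\varphi)$. Since $|\A_R-\CC|\le CR|x|$, we obtain
\begin{equation}\label{eq:weakY}
\norm Y_{H^{-5}(-3,1;W_0)}\le CR.
\end{equation}

We now gain regularity near the origin. Let $d>0$ be so small that $c(t_1-2d)>\bar c(t_1+d)+3d$ for every $t_1\in[\frac12,2]$. We split the load of $U$ into finitely many pieces, each supported in a set $\{|t+t_1|\le d,\ |x|\le\bar c(t_1+d)\}$. To each piece we apply Lemma~\ref{lem:escape}, with $d_0=2d$ and $d_1=\bar c(t_1+d)+d$. It follows that $U$ and $U^0$ are bounded in $C^m([-d,d];H^1(B_d^*))$ for every $m$, uniformly in $R$. Interpolation in time with~\eqref{eq:weakY} gives
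\[
\norm Y_{C^3([-d,d];H^1(B_d^*))}\le CR^{3/4}.
\]
For $|t|\le d$ we can therefore apply Lemma~\ref{lem:tip} to $Y$, with $F_0$ and $F_1$ as in~\eqref{eq:diff} and with the bound $CR^{3/4}$. We obtain a vector $\kappa$ and a number $\varrho_K>0$ such that
\[
|\kappa|\le CR^{3/4},\qquad|\spr{q_U^\varrho-\kappa}\eta|\le CR^{3/4}\varrho^{1/4}\quad\text{for }\varrho\le\varrho_K.
\]
For $\varrho\ge\varrho_K$ we have $|\spr{q_U^\varrho}\eta|\le CR$. For bounded $\varrho$ this follows from~\eqref{eq:diff} and~\eqref{eq:weakY}, and for large $\varrho$ the pairing vanishes because $q_U=0$ for $t<-2$. Taking $\varrho=r/R$ and multiplying by $\mathcal MR^{-1/2}$, we get~\eqref{eq:qR}.

\emph{Step 3: conclusion.} Let $k(t_0):=k_f+\sum_Rk_R$. Summing~\eqref{eq:qf} and~\eqref{eq:qR} we obtain~\eqref{eq:sup}, and~\eqref{eq:key} with error $Cr^{1/4}(1+|\log r|)$. If $\int\eta=1$, then $k$ is the uniform limit of the continuous functions $t_0\mapsto\spr{q^{t_0,r}}\eta$. For $t_0=0$ we have $F=0$, so $k(0)=k_f$.
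\end{proof}

We now recover the jump and the traction from $q$.

\begin{lemma}\label{lem:asym}
The families $\phi^{t_0,r}$ and $\sigma^{t_0,r}$ are bounded in $\mathcal D'$ as $r\to0$, locally uniformly in $t_0$. If $s$ is differentiable at $t_0$ and $v:=\dot s(t_0)$, then in $\mathcal D'$
\begin{equation}\label{eq:asym}
\phi_j^{t_0,r}\to\frac{2k_j(t_0)}{\sqrt\pi M_j(v)}(vt-x_1)_+^{1/2},\qquad\sigma_j^{t_0,r}\to\frac{n_0M_j(-v)k_j(t_0)}{\sqrt\pi}(x_1-vt)_+^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the rescaling of the open set $\{x_1<s(t)\}$, and let $e^{t_0,r}:=(q^-)^{t_0,r}-k(t_0)1_{\mathcal C}$. For $n$ large, set
\[
\mathsf m(r):=\sup\bigl\{|\spr{e^{t_0,r}}\eta|:\ t_0\le T_0-4r,\ \eta\in C_c^\infty(B_1),\ \norm\eta_{C^n}\le1\bigr\}.
\]
We show that $\mathsf m(r)\to0$. By~\eqref{eq:crude}, $r^{1/2}\mathsf m(r)$ is bounded.

Let $\e\in(0,\frac12)$. Since $\partial\mathcal C$ is a Lipschitz graph, we can write $\eta=\eta_0+\sum_{i=1}^N\eta_i$ with $N\le C/\e$. Here $\eta_0$ vanishes near $\partial\mathcal C$ and $\norm{\eta_0}_{C^n}\le C\e^{-n}$. For $i\ge1$, the function $\eta_i$ is supported in a disc of radius $\e$ centered on $\partial\mathcal C$, and $\norm{\eta_i(\e\,\cdot)}_{C^n}\le C$.

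The distribution $e^{t_0,r}$ equals $q^{t_0,r}-k(t_0)$ in $\mathcal C$ and vanishes outside $\overline{\mathcal C}$. By~\eqref{eq:key}, applied at time $t_0+2r$, and by the continuity of $k$, its pairing with $\eta_0$ tends to $0$ uniformly. The pairing with $\eta_i$ is at most $C\e^2(\mathsf m(\e r)+o(1))$, as we see by rescaling around the center of its disc. Hence
\[
\mathsf m(r)\le C\e\,\mathsf m(\e r)+\omega_\e(r),
\]
where $C$ is independent of $\e$, and $\omega_\e$ is nondecreasing with $\omega_\e(0^+)=0$. Choose $\e$ such that $C\e^{1/2}\le\frac12$. Then
\[
r^{1/2}\mathsf m(r)\le\tfrac12(\e r)^{1/2}\mathsf m(\e r)+r^{1/2}\omega_\e(r),
\]
and iteration gives $\mathsf m(r)\le2\omega_\e(r)\to0$.

Test functions with larger support are handled by changing $r$, and the same argument applies to $q^+$. Since $T_0$ is arbitrary, $(q^\pm)^{t_0,r}$ are bounded in $\mathcal D'$, locally uniformly in $t_0$. At points of differentiability they converge to $k(t_0)1_{\{\pm(x_1-vt)>0\}}$. We conclude by inverting the convolutions in~\eqref{eq:q} and using~\eqref{eq:steady}.
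\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
\emph{Step 1: identity~\eqref{eq:flux} for smooth $f$.} If $X_0=X_1=0$, the flow of $X$ fixes the plane $\{x_2=0\}$. The test function in~\eqref{eq:inner1} then has no jump, so $\mathcal N(u;X)=0$. It remains to consider $X=\chi\bar b$, where $\bar b=(\bar b_0,\bar b_1)$ is a constant vector of the $(t,x_1)$--plane. Choose an odd function $\omega\in C_c^\infty(\R^2)$ with $\int b\,\omega(b)\,\de b=\bar b$. By~\eqref{eq:inner2},
\[
\mathcal N(u;\chi\bar b)=\lim_{r\to0}\frac1r\int\omega(b)\,\mathcal R\bigl(u;\chi\,u(\cdot+rb)\bigr)\,\de b.
\]
We express $\mathcal R$ by~\eqref{eq:traction} and insert $1=\frac1r\int\zeta(\frac{t-t_0}r)\,\de t_0$, where $\zeta\in C_c^\infty(\R)$ has integral $1$. After rescaling, the expression under the limit becomes $\int I_r(t_0)\,\de t_0$, with
\[
I_r(t_0):=\Bigl\langle\sigma^{t_0,r},\ \zeta(t)\int\omega(b)\,\Xi_{r,b}\,\phi^{t_0,r}(\cdot+b)\,\de b\Bigr\rangle.
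\]
The matrix $\Xi_{r,b}$ collects the rescaled factors $\chi$, $O^T$, and $O(\cdot+b)$, and it converges locally in $C^\infty$ to $\chi(t_0,s(t_0),0)I$. The supports of the two entries of the pairing meet in a fixed compact set. By Lemma~\ref{lem:asym}, the first entry is bounded in $\mathcal D'$, the second is locally bounded in $C^\infty$, and both converge for a.e.\ $t_0$. Since $\int_0^dy^{-1/2}(d-y)^{1/2}\,\de y=\frac\pi2d$, formula~\eqref{eq:asym} gives
\[
I_r(t_0)\to\chi\,n_0\sum_{j=1}^2g_j(v)k_j(t_0)^2\int\omega(b)(vb_0-b_1)_+\,\de b=\chi\,G(t_0)(v\bar b_0-\bar b_1),
\]
where $\chi$ is evaluated at the tip and we used that $\omega$ is odd. Dominated convergence yields~\eqref{eq:flux}.

\emph{Step 2: estimates and uniqueness.} The energy density is integrable, so in~\eqref{eq:flux} we may take fields $X$ independent of $x$. In the sense of distributions we obtain
\[
\frac{\de}{\de t}\frac{\norm{\dot u}^2+(\A\nabla u,\nabla u)}2=(f,\dot u)-G\dot s,\qquad\frac{\de}{\de t}(\dot u,\partial_1u)=G+(f,\partial_1u)+\frac12(\partial_1\A\nabla u,\nabla u).
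\]
Since $G\dot s\ge0$, the first identity gives $\mathcal M\le C\norm f_{L^2}$. In particular $u=0$ if $f=0$, which proves uniqueness for every $f\in\mathcal F$. The second identity gives $\int_{-1}^{T_0}G\,\de t\le C\norm f_{L^2}^2$. As $g_j(\dot s)\ge g_j(\bar c)>0$, we deduce
\begin{equation}\label{eq:L2}
\norm k_{L^2(-1,T_0)}\le C\norm f_{L^2},
\end{equation}
uniformly on $\mathfrak A\times\mathcal S$. The maps $f\mapsto u$ and $f\mapsto k$ are linear, so they extend by continuity to $\mathcal F$, and $(i)$ persists. Property $(iii)$ follows from Lemma~\ref{lem:key} by density, thanks to~\eqref{eq:sup}.

\emph{Step 3: continuity.} By~\eqref{eq:L2} it suffices to consider a fixed smooth $f$. Let $(\A_n,O_n,s_n)\to(\A,O,s)$. The solutions $u_n$ have bounded energy. Every weak limit is a model solution for $(\A,s)$, because a test function for $s$ becomes a test function for $s_n$ after a translation by $\norm{s_n-s}_\infty$ in the direction $-e_1$. By uniqueness $u_n\rightharpoonup u$, and so the jumps and the tractions converge in $\mathcal D'$. Therefore $\spr{q_n^{t_0,r}}\eta\to\spr{q^{t_0,r}}\eta$ for fixed $t_0$, $r$, and $\eta$. Since~\eqref{eq:key} is uniform in $n$, we obtain $k_n\to k$ pointwise. By~\eqref{eq:sup}, the convergence holds in $L^2_{loc}$.
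\end{proof}

\section{Localization and Griffith's Criterion}\label{s:proof}

We return to $\Omega$. Fix $\ell'<\ell$, and suppose that at time $t_1$ the crack has length $l\in[s_0,\ell']$. Choose Cartesian coordinates such that $\gamma(l)=0$ and $\gamma'(l)=e_1$. If $\varkappa$ is the curvature of $\gamma$, we define near the origin
\[
\Phi(y):=\gamma(l+y_1)+h(y)\,\gamma'(l+y_1)^\perp,\qquad\text{where }\ h-\tfrac12\varkappa(l+y_1)h^2=y_2,\quad h(y_1,0)=0.
\]
Then $\det\nabla\Phi=1$, and $\nabla\Phi(y_1,0)$ is a rotation. For $\delta>0$ we set
\[
\tilde u(t,y):=\delta^{-1/2}u(t_1+\delta t,\Phi(\delta y)),\qquad\tilde f(t,y):=\delta^{3/2}f(t_1+\delta t,\Phi(\delta y)),\qquad\tilde s(t):=\frac{s(t_1+\delta t)-l}\delta.
\]
This scaling preserves speeds and energy release rates. We regard $\tilde s|_{[0,1]}$ as an element of $\mathcal S$. The transformed tensor has quadratic form $\CC(F\nabla\Phi^{-1})\cdot(F\nabla\Phi^{-1})$, where $\nabla\Phi^{-1}$ is the inverse of the matrix $\nabla\Phi(\delta y)$. By isotropy it satisfies (A3) with $O(y_1):=\nabla\Phi(\delta y_1,0)$. By means of a fixed cut--off function we interpolate this tensor to $\CC$ in $B_{2L}\setminus B_L$, and likewise the angle of $O$ to $0$.

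We fix $\delta$ so small that (A1) and (A2) hold, and that $\Phi(B_{2L\delta})$ is contained in $\Omega\cap B_{r_0/2}$ and meets the path only along the image of the axis. Then $\Psi=0$ in this set for $t\in[t_1,t_1+\delta]$. The number $\delta$ depends on $\gamma$ and $\ell'$, but not on $l$, on the motion, or on $u^0,u^1,f$.

We now encode the Cauchy data in a force. Let $\chi\in C_c^\infty(B_L)$ be equal to $1$ on $B_{L-1}$. Let $\bar f:=\chi\tilde f$ for $0<t<1$, and $\bar f:=0$ otherwise. Let $\bar u$ be the solution for the stationary crack, with tensor $\A$, force $\bar f$, and Cauchy data $(\chi\tilde u(0),\chi\partial_t\tilde u(0))$ at $t=0$. Given a smooth function $\zeta$, equal to $0$ for $t\le-\frac12$ and to $1$ for $t\ge-\frac14$, we set
\begin{equation}\label{eq:fstar}
f^*:=\zeta\bar f+2\dot\zeta\,\partial_t\bar u+\ddot\zeta\,\bar u\in\mathcal F.
\end{equation}
This force does not depend on the motion after $t_1$. The model solution $u^*$ for $(\A,\tilde s,f^*)$ equals $\zeta\bar u$ for $t\le0$.

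\begin{lemma}\label{lem:local}
For every motion the weak solution is unique, and $(u,\dot u)$ is strongly continuous. It has an energy release rate $G$, and~\eqref{eq:balance} holds for every $t$. On $(t_1,t_1+\delta)$, up to the scaling of time, $G$ is the function given by Theorem~\ref{thm:model} for $(\A,O,\tilde s,f^*)$.
\end{lemma}

\begin{proof}
Let $u$ be any weak solution, continued after $T$ with a stationary crack. We localize as in~\cite[Section 5]{CS}. The function $w:=\tilde u-u^*$, extended by $0$ for $t<0$, solves the homogeneous equation in $(-\infty,1)\times B_{L-1}$. The tip stays in $B_{c_L}$. By~\eqref{eq:inner2}, applied in the time direction, $w$ satisfies the local conservation of energy in $B_{L-1}\setminus\overline B_{c_L}$. For small $\varepsilon_0$ the energy flux is at most $2c_L$ times the energy density. Hence $w=0$ near $\partial B_{L/2}$ for $t<1$. Then $w1_{B_{L/2}}$, continued after $t=1$, is a model solution with zero force. By uniqueness,
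\[
\tilde u=u^*\quad\text{in }(0,1)\times B_{L/2}.
\]

Consequently $\tilde u$ satisfies~\eqref{eq:flux} for fields supported in this cylinder. If a field as in Definition~\ref{def:G} vanishes near the tip, its flow preserves the crack, and $\mathcal N=0$ by~\eqref{eq:inner1}. A partition of unity shows that the function $G$ of the model is the energy release rate on $(t_1,t_1+\delta)$. These intervals cover $(0,T)$, and Definition~\ref{def:G} determines $G$ uniquely on their overlaps.

To prove the energy balance, let $\zeta_1\in C_c^\infty(t_1,t_1+\delta)$, and let $\chi_1\in C_c^\infty(\Phi(B_{L\delta/2}))$ be equal to $1$ near the trajectory of the tip. We use~\eqref{eq:flux} with $X=(\zeta_1\chi_1,0)$. We also test the equation with
\[
\zeta_1(t)(1-\chi_1)\frac{u(t+h)-u(t-h)}{2h}.
\]
The non--viscous terms converge as in~\eqref{eq:inner2}. The definition of $\Psi E\dot u$ gives $\partial_t(\Psi Eu)=\dot\Psi Eu+\Psi E\dot u\in L^2$, and $\Psi$ is Lipschitz. Hence $\Psi(Eu(\cdot+h)-Eu(\cdot-h))/2h\to\Psi E\dot u$ in $L^2$. Since $\Psi=0$ on $\supp\chi_1$, the sum of the two identities reads
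\[
\dot{\mathcal E}+(\mathbb B\Psi E\dot u,\Psi E\dot u)+G\dot s=(f,\dot u)\quad\text{in }\mathcal D'(0,T).
\]
Applied to the difference of two solutions, extended by $0$ to negative times, this gives uniqueness.

By uniqueness and~\cite[Theorem 3.1]{CS}, applied with an arbitrary initial time, $\mathcal E$ is right--continuous. So~\eqref{eq:balance} holds for every $t$. Then $\mathcal E$ is continuous, and the weak continuity of $(u,\dot u)$ improves to strong continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x\in\Omega$ and $k\in\R^2$. If $k\ne0$, the function
\[
v\mapsto\frac{n_0}2\sum_{j=1}^2g_j(v)k_j^2-G_c(x,v)
\]
is continuous and strictly decreasing from $[0,\bar c]$ to $[-\infty,\infty)$. If $k=0$, it is negative. Hence there is exactly one $v=\mathsf v(x,k)\in[0,\bar c]$ at which it is nonpositive if $v<\bar c$ and nonnegative if $v>0$. The function $\mathsf v$ is bounded and has closed graph, so it is continuous. By Lemma~\ref{lem:local}, condition~\eqref{eq:law} on $(t_1,t_1+\delta)$ is equivalent to
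\begin{equation}\label{eq:fixed}
\tilde s(t)=\int_0^t\mathsf v\bigl(\gamma(l+\delta\tilde s(\tau)),\,k[\tilde s](\tau)\bigr)\,\de\tau\quad\text{for }t\in[0,1],
\end{equation}
where $k[\tilde s]$ is the function associated with $(\A,O,\tilde s,f^*)$. By Theorem~\ref{thm:model}$(ii)$, the right--hand side defines a continuous map from $\mathcal S$ to itself. Schauder's theorem provides a fixed point.

Thus every Griffith evolution on $[0,t_1]$ with $s(t_1)\le\ell'$ extends to $[0,t_1+\delta]$. We start from $t_1=0$ and iterate. The steps are bounded from below as long as $s$ stays away from $\ell$, so either they cover $[0,\infty)$ or $s$ tends to $\ell$.
\end{proof}

\section{Evolutions with a Free Crack Path}\label{s:free}

Let $\mathcal G$ be a nonempty set of paths satisfying (H1), which coincide on $[0,s_0]$ and form a compact subset of $C^\infty([0,\ell];\R^2)$. For instance, one can take all the continuations of the initial crack which satisfy given bounds on their derivatives and the geometric constraints of~\cite{DMLT2}, namely a lower bound on the distance from $\partial\Omega$ and a uniform tangent disc condition. We fix the data and a time $T$ such that $\ell':=s_0+\bar c\,T<\ell$.

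\begin{theorem}\label{thm:free}
Consider the Griffith evolutions on $[0,T]$ with path in $\mathcal G$.
\begin{itemize}
\item[$(i)$] The corresponding pairs $(\gamma,s)$ form a nonempty compact subset of $\mathcal G\times C^0([0,T])$. If $(\gamma_n,s_n)\to(\gamma,s)$ in this set, then $\dot s_n\to\dot s$ and $G_n\to G$ in $L^1(0,T)$, and $(u_n,\nabla u_n,\dot u_n)(t)\to(u,\nabla u,\dot u)(t)$ in $L^2(\Omega)$ for every $t$.
\item[$(ii)$] For every $\eta>0$ one of them, $(\gamma,s,u)$, satisfies the following maximal dissipation condition. There is no such evolution $(\hat\gamma,\hat s,\hat u)$ for which, for some $0\le\tau_0<\tau_1\le T$,
\[
\hat s=s\text{ on }[0,\tau_0],\qquad\hat s>s\text{ on }(\tau_0,\tau_1],\qquad\hat s(\tau_1)>s(\tau_1)+\eta.
\]
\end{itemize}
\end{theorem}

\begin{proof}
$(i)$ The set is nonempty by Theorem~\ref{thm:main}. Given a sequence in it, we may assume that $\gamma_n\to\gamma$ in $\mathcal G$ and $s_n\to s$ uniformly. Let $u$ be the weak solution for $(\gamma,s)$.

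There are diffeomorphisms of $\overline\Omega$, equal to the identity near $\partial\Omega$ and converging to it in $C^2$, which map $\gamma([0,\ell'])$ onto $\gamma_n([0,\ell'])$. In particular the Korn constants are uniform. By~\eqref{eq:balance}, the energy and the viscous dissipation of $u_n$ are bounded. A test function for $(\gamma,s)$ is approximated by test functions for $(\gamma_n,s_n)$: we slide it backwards along $\gamma$ by $\norm{s_n-s}_\infty$ and transport it by these diffeomorphisms. Moreover, $\Psi_n$ and $\nabla\Psi_n$ converge uniformly. Hence every weak limit of $u_n$ is a weak solution for $(\gamma,s)$, and it equals $u$ by Lemma~\ref{lem:local}. For $\varphi\in C_c^\infty(\Omega)$ the functions $(u_n,\varphi)$ and $(\dot u_n,\varphi)$ are equicontinuous in time. Therefore $(u_n,\nabla u_n,\dot u_n)(t)$ converges weakly in $L^2$ for every $t$.

By compactness, the same $\delta$ can be used in Section~\ref{s:proof} for all paths in $\mathcal G$. Assume that the convergence is strong at time $t_1$, as it is for $t_1=0$. Then the pairs $(\A_n,O_n)$ built at $\gamma_n(s_n(t_1))$ converge in $C^\infty$, and the forces~\eqref{eq:fstar} converge in $\mathcal F$. By Theorem~\ref{thm:model}$(ii)$ we have $k_n\to k$ in $L^2$, so we can pass to the limit in~\eqref{eq:fixed}. It follows that, on $[t_1,t_1+\delta]\cap[0,T]$, the limit satisfies~\eqref{eq:law}, and $\dot s_n\to\dot s$ and $G_n\to G$ in $L^1$.

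Both $u_n$ and $u$ satisfy~\eqref{eq:balance}. Hence, at every time of this interval, the sum of the energy and the viscous dissipation converges. Each of the two terms is weakly lower semicontinuous, so the energy converges. By Korn's inequality the convergence is strong. We conclude in finitely many steps.

$(ii)$ We use the selection procedure of~\cite{DMLT1,DMLT2}. Let $0=t_0<\dots<t_N=T$ be a partition with mesh smaller than $\eta/\bar c$. Let $\mathcal K_0$ be the compact set in $(i)$, and let $\mathcal K_j$ be the set of maximizers of $\int_{t_{j-1}}^{t_j}s\,\de t$ in $\mathcal K_{j-1}$. These sets are nonempty and compact. Take $(\gamma,s)\in\mathcal K_N$, and suppose that a competitor as in the statement exists, with $\tau_0\in[t_{j-1},t_j)$. Then $(\hat\gamma,\hat s)\in\mathcal K_{j-1}$. Moreover $\bar c(\tau_1-\tau_0)>\eta$, so $\tau_1>t_j$. Thus $\hat s$ has a larger integral than $s$ on $[t_{j-1},t_j]$, which contradicts $(\gamma,s)\in\mathcal K_j$.
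\end{proof}

\begin{remark}
The competitors in~\cite{DMLT2} are the energy--balanced evolutions which obey the a priori regularity bounds. Here they are all the Griffith evolutions, and the selected one satisfies Griffith's criterion for every value of $\eta$.
\end{remark}

\section{Griffith's Dynamic Energy--Dissipation Balance with Constant Toughness}\label{s:const}

We finally let $G_c$ be a positive constant, and we assume that the data are regular near the initial tip. This means that $f\in H^1(0,1;L^2(\Omega))$ and that, for some disc $B$ centered at $\gamma(s_0)$, we have $u^1\in H^1(B\setminus\Gamma_0)$ and
\[
|(\CC Eu^0,E\varphi)|\le C\norm\varphi\quad\text{for every }\varphi\in V_{s_0}\text{ supported in }B.
\]
The last condition holds, for instance, if $u^0$ is in equilibrium under a body force in $L^2$. By Lemma~\ref{lem:tip}, applied in the coordinates of Section~\ref{s:proof}, $u^0$ has an opening coefficient $\beta^0$. It is determined by the leading term of the jump of $u^0$. The static energy release rate of $u^0$ is given by Irwin's formula $G_0:=\frac\pi8n_0|\beta^0|^2$.

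\begin{theorem}\label{thm:const}
Under these assumptions, let $\bar c$ be so close to $c_R$ that $g_j(\bar c)G_0<G_c$ for $j=1,2$. Then for every Griffith evolution there is $T>0$ such that $s\in C^1([0,T])$ and $\dot s<\bar c$ on $[0,T]$. In particular~\eqref{eq:griffith} holds on $[0,T]$, and for every $t\in[0,T]$
\[
\mathcal E(t)+\int_0^t(\mathbb B\Psi E\dot u,\Psi E\dot u)\,\de\tau+G_c\,\mathcal H^1(\Gamma_t\setminus\Gamma_0)=\mathcal E(0)+\int_0^t(f,\dot u)\,\de\tau.
\]
Moreover, $\dot s(0)>0$ if and only if $G_0>G_c$. In this case $\dot s(0)$ is the unique solution $v$ of
\[
\frac\pi8n_0\bigl(g_1(v)(\beta_1^0)^2+g_2(v)(\beta_2^0)^2\bigr)=G_c.
\]
\end{theorem}

\begin{proof}
We take $t_1=0$ in Section~\ref{s:proof}, and $\delta\le1$ so small that $\Phi(B_{2L\delta})\subset B$. The proof of Lemma~\ref{lem:local} uses the Cauchy data of $\bar u$ only in $B_{L-1}$, and $\bar f$ only in $(0,1)\times B_{L-1}$. We may therefore modify them elsewhere.

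We extend $\chi\tilde f$ to a function $\bar f\in H^1(\R;L^2)$. Away from the tip, $\tilde u(0)$ is of class $H^2$ on each side of the crack. Hence the tractions of $\chi\tilde u(0)$ on the two faces belong to $H^{1/2}$ and are supported in $\supp\nabla\chi$. We may assume that this set is disjoint from $\overline B_{L-1}$. We remove these tractions by subtracting a function which is $H^2$ on each side, has zero trace, and vanishes in $B_{L-1}$. The Cauchy data then belong to $D(H)\times W_0$. Therefore $\bar u\in C^2(\R;L^2)$ and $f^*\in H^1(\R;L^2)$.

By Theorem~\ref{thm:model}$(iii)$, $k$ is continuous and $k(0)=\frac{\sqrt\pi}2\beta^0$. By~\eqref{eq:fixed}, $\dot s$ is continuous near $0$, with $\dot s(0)=\mathsf v(\gamma(s_0),k(0))$. The choice of $\bar c$ gives $\dot s(0)<\bar c$. All the assertions now follow from the definition of $\mathsf v$ and from~\eqref{eq:balance}.
\end{proof}

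Together with Theorem~\ref{thm:main}, this shows that the model of~\cite{CS} escapes the viscoelastic paradox for every smooth path and all regular supercritical data.

\end{document}
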